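\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\renewcommand{\AA}{\mathbf{A}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\f}{\mathrm{f}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
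\newcommand{\half}{\tfrac12}
\newcommand{\stbt}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}

\title{Deligne's conjecture for the spin $L$-function of $\GSp_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Deligne's conjecture, up to algebraic factors, for all critical values of all Dirichlet twists of the degree 4 $L$-function of a cuspidal representation of $\PGSp_4$ of general type, provided that its weight $(k_1,k_2)$ has $k_2 \ge 5$ and one of its quadratic twists has root number $+1$. The periods are Deligne's own, for the motive in the cohomology of the Siegel threefold; earlier algebraicity theorems use automorphic periods whose relation to these was unknown. The main tool is a pair of theta correspondences with $\Mp_4$, whose composite exchanges the holomorphic and generic members of an $L$-packet and is compatible with modular symbols.
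\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Critical $L$-values for $\GSp_4$}

Let $\Pi$ be a cuspidal automorphic representation of $\GSp_4$ over $\QQ$ with trivial central character, whose $L$-packet contains a holomorphic Siegel modular form of weight $(k_1,k_2)$, with $k_1 \ge k_2 \ge 3$. We suppose that $\Pi$ is \emph{of general type}, meaning that its transfer to $\GL_4$ is cuspidal, and we take its finite part $\Pi_\f$ to be the generic member of the packet. Let $L(\Pi,s)$ be its spin $L$-function, without $\Gamma$-factors, with centre of symmetry $s=\half$.

The $\Pi_\f$-part of the degree 3 cohomology of the Siegel threefold gives the realisations of a rank 4 motive $\cM$. We choose the Tate twist for which $\cM$ has weight 3. Then $L(\cM,s) = L(\Pi,s-\tfrac32)$ \cite{We,Ca}, and an integer $j$ is critical when $|j-2| \le \tfrac{k_1-k_2}{2}$. Let $\cM_\B^{\pm}$ be the eigenspaces of the real Frobenius $F_\infty$ on the Betti realisation. Deligne's periods $c^\pm(\cM)$ are the determinants, in rational bases, of the comparison maps
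\[ \cM_\B^{\pm}\otimes\CC \longrightarrow (\cM_{\dR}/F^2\cM_{\dR})\otimes\CC. \]
These are $2\times2$ determinants of integrals of algebraic differential forms on the threefold. Up to algebraic factors, the conjecture of \cite{De} reads as follows.

\begin{conjecture}[Deligne]\label{conj:deligne}
For every Dirichlet character $\rho$ and every critical integer $j$,
\[ \frac{L(\Pi\otimes\rho,\, j-\tfrac32)}{(2\pi i)^{2j}\, c^{\pm}(\cM)} \in \Qb, \qquad \pm = (-1)^j\rho(-1). \]
\end{conjecture}

\subsection{Known results}

Algebraicity is known with respect to several kinds of automorphic period.

\subsubsection{Coherent cohomology}
Harris \cite{Ha} related the critical values to his ``occult periods'', which compare the rational structure on coherent cohomology with one coming from Bessel models. Loeffler, Pilloni, Skinner and Zerbes \cite{LPSZ} showed that a product of two critical values of opposite signs is governed by a Whittaker period attached to coherent $H^2$. The same period controls $\GSp_4\times\GL_2$ when the $\GL_2$ form has small weight. Loeffler and Rivero \cite{LR} treated a range of larger weights using the period attached to $H^1$. Comparing with Morimoto \cite{Mo}, they identified that period with the Petersson norm of a holomorphic form when $k_2>6$. Chen \cite{Ch} has proved related period relations.

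\subsubsection{Betti cohomology of $\GL_4$}
Applied to the transfer of $\Pi$, the work of Ash--Ginzburg \cite{AG} and Grobner--Raghuram \cite{GR} gives one period for each sign, and Harder--Raghuram \cite{HR} treat ratios of successive critical values. These periods come from a locally symmetric space which is not an algebraic variety.

\subsubsection{Motivic periods}
Yoshida \cite{Yo} worked out the relations between motivic and automorphic periods which Deligne's conjecture predicts. Lemma's regulator formula \cite{Le1} involves both an occult period and a Deligne period, and Horawa--Prasanna \cite{HP} assume the low-weight analogue of Conjecture \ref{conj:deligne}. When $\Pi$ is a functorial lift from $\GL_2$, there are results for the motive built from the $\GL_2$ form. We know of no earlier case of Conjecture \ref{conj:deligne} in which $\Pi$ is not such a lift.

\subsection{Our results}

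\begin{theorem}\label{thm:main}
Suppose that $k_2\ge5$, and that $\varepsilon(\Pi\otimes\chi_0,\half)=+1$ for some Dirichlet character $\chi_0$ with $\chi_0^2=1$. Then Conjecture \ref{conj:deligne} holds for $\Pi$.
\end{theorem}

There is no restriction on the level, and no non-vanishing hypothesis. In level one the root number is $(-1)^{k_2}$. In general, twisting by a quadratic character $\chi_0$ unramified at the conductor $N_\Pi$ multiplies the root number by $\chi_0(N_\Pi)$. This gives:

\begin{corollary}
Conjecture \ref{conj:deligne} holds in each of the following cases.
\begin{enumerate}[(1)]
\item $\Pi$ is generated by a cuspidal eigenform for $\Sp_4(\ZZ)$, scalar- or vector-valued, which is not a Saito--Kurokawa lift, and $k_2\ge6$ is even.
\item $k_2\ge5$ and $N_\Pi$ is not a square.
\end{enumerate}
\end{corollary}

\begin{notation}
For $x,y\in\CC^\times$ we write $x\sim y$ if $x/y\in\Qb$. For an algebraic group $G$ we write $[G]=G(\QQ)\backslash G(\AA)$.
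\end{notation}

In the proof we first replace $\Pi$ by a quadratic twist, and find an odd quadratic character $\chi$, so that $L_+=L(\Pi,\half)$ and $L_-=L(\Pi\otimes\chi,\half)$ are both non-zero. The theorem then reduces to the two relations
\[ c^+/c^-\sim L_+/L_-, \qquad \pi^8 c^+c^-\sim L_+L_-. \]
The product $c^+c^-$ is determined by Petersson norms, and we assemble the second relation from known period formulae.

The first relation is the main point. The determinants $c^\pm$ involve the holomorphic and the generic member of the packet simultaneously, and their individual entries are not expected to be $L$-values. We realise the entries as integrals over cycles attached to the Siegel Levi subgroup, but we never evaluate them. Theta lifting turns them into Fourier coefficients, of indefinite index, of two cusp forms on $\Mp_4$. The same two cusp forms are also theta lifts from the packet of $\Pi\otimes\chi$, for an additive character of the opposite sign, with the holomorphic and generic members \emph{exchanged}. So the period matrices for the two signs agree after interchanging and rescaling their rows. The scaling factors are given by the Rallis inner product formula.

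\begin{remark}
We do not prove the Galois-equivariant refinement of Conjecture \ref{conj:deligne}. The bound $k_2\ge5$ is needed for the convergence in Lemma \ref{lem:conv}. The sign condition is essential to the method, since without it all the theta lifts vanish. Like \cite{LPSZ,LR}, we use Arthur's classification \cite{Ar,GeT} throughout.
\end{remark}

\subsection{Connection with other works}

In rank one, the comparison of Betti periods through forms of half-integral weight goes back to Shimura \cite{Sh3}; see also Prasanna \cite{Pr}. There the eigenspaces of $F_\infty$ are lines, so neither the exchange within a packet nor the linear independence problem of \S\ref{sect:betti} arises. We determine one archimedean constant by testing on endoscopic lifts, a device used by Chen and Ichino \cite{CI}; the algebraic cycle needed for the test was studied by Lemma \cite{Le2} and Sweeting \cite{Sw}. The use of Cartan products in \S\ref{sect:arch} follows Sun \cite{Su}. The Fourier--Jacobi coefficients in \S\ref{sect:whittaker} are those of Ikeda \cite{Ik}.

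\section{The group $G$ and its Shimura variety}

\subsection{Groups and parabolics}

We identify $G=\PGSp_4$ with $\SO(V)$, where $V=\QQ e\oplus U\oplus\QQ e'$ has quadratic form $q(x)=\half(x,x)$. Here $e,e'$ are isotropic with $(e,e')=1$, and their orthogonal complement $U$ is the sum of a hyperbolic plane and $\langle1\rangle$. Twists of representations are taken through the multiplier $\nu$.

The Siegel parabolic $MN$ is the stabiliser of $\QQ e$. In symplectic coordinates $N=\Sym_2$ is the group of symmetric $2\times2$ matrices, and $m=\diag(A,\nu\,{}^t\!A^{-1})\in M$ acts on $e$ by
\[ t(m)=\det A/\nu. \]
We have $M=\GL_1\times M^1$, where $M^1=\ker t=\SO(U)\cong\PGL_2$. We write $H$ for the stabiliser of $e+e'$, which is $(\GL_2\times_{\GL_1}\GL_2)/\GL_1$.

Choose an orthogonal basis $u_0,u_1,u_2,w_1,w_2$ of $V_\RR$ with $q(u_k)=1$, $q(w_k)=-1$, $u_1=e+e'$ and $w_1=e-e'$. It determines a connected compact subgroup $K=\SO(3)\times\SO(2)$, which we may assume fixes the point $i1_2$ of the Siegel upper half-space, and a complexified Cartan decomposition $\mathfrak g=\mathfrak k\oplus\fp$, with $\fp=\fp^+\oplus\fp^-$. We set $\fp_M=\fp\cap\mathfrak m$. Let $K_M$ be the group of rotations of the $(u_0,u_2)$-plane, which is the identity component of $K\cap M(\RR)$.

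Let $\iota\in M^1(\RR)$ be the element which negates $u_2$ and $w_2$ and fixes the other basis vectors. It represents the non-identity component of $G(\RR)$. Since $\fp_M$ has basis $u_1\wedge w_1$, $u_0\wedge w_2$, $u_2\wedge w_2$, the element $\iota$ acts on $\wedge^3\fp_M$ by $-1$.

\subsection{Representations}

Put
\[ (\mu_1,\mu_2)=\left(\tfrac{k_1+k_2}{2}-3,\tfrac{k_1-k_2}{2}\right),\qquad (\lambda_1,\lambda_2)=(\mu_1+\tfrac32,\mu_2+\half),\qquad r=\mu_1-\mu_2=k_2-3. \]
Let $V_\mu$ be the Cartan product of $r$ copies of $V$ and $\mu_2$ copies of $\wedge^2V$. We identify it with its dual.

Two discrete series of $G(\RR)$ have cohomology with coefficients in $V_\mu$: the holomorphic one $\Pi_{1,\infty}$ and the generic one $\Pi_{2,\infty}$. As a $(\mathfrak g,K)$-module, $\Pi_{i,\infty}=D_i\oplus\overline{D}_i$, where $D_1$ and $D_2$ have Harish-Chandra parameters $(\lambda_2;\lambda_1)$ and $(\lambda_1;\lambda_2)$. By \cite{VZ}, the space
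\[ H^3(\mathfrak g,K;D_i\otimes V_\mu)=\Hom_K(\wedge^3\fp\otimes V_\mu,D_i) \]
is a line, and we fix a generator $\mathbf c_i$.

By Arthur's classification, both $\Pi_i=\Pi_{i,\infty}\otimes\Pi_\f$ are cuspidal with multiplicity one, and $\Pi_2$ is globally generic. They are tempered at all places \cite{Ca}. The representation $\Pi_\f$ has a model over a number field $E\subset\RR$, because it is unitary and self-dual and has a one-dimensional space of paramodular new vectors \cite{RS}. We call the vectors of the resulting $\Qb$-structure \emph{algebraic}. We fix an invariant inner product on $\Pi_\f$ which is algebraic on them, and an inner product on each $\Pi_{i,\infty}$ depending only on the weight. We then fix \emph{isometric} embeddings of the $\Pi_{i,\infty}\otimes\Pi_\f$ into $L^2([G])$, for Tamagawa measure.

\subsection{Cohomology}

Let $Y_G$ be the tower of Shimura varieties for $G$, with complex points $[G]/K$, and $\cV_\mu$ the variation of Hodge structure of weight 0 attached to $V_\mu$. For $?\in\{\B,\dR\}$ we set
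\[ \cM_?=\Hom_{G(\AA_\f)}\bigl(\Pi_\f,H^3_{?,c}(Y_G,\cV_\mu)\otimes E\bigr). \]
We use the following standard facts; see \cite{FC,We,Le1}.
\begin{itemize}
\item The Hecke eigenvalues of $\Pi_\f$ do not occur in the boundary cohomology, and $\cM_\B$ has dimension 4. The generators $\mathbf c_i$ and our chosen embeddings define elements $\eta_1,\eta_2\in\cM_\B\otimes\CC$, with $\eta_i$ of Hodge type $(\tfrac32+\lambda_i,\tfrac32-\lambda_i)$. They span $F^2\cM_{\dR}\otimes\CC$.
\item Cup product and integration give a perfect alternating $E$-valued pairing $\langle-,-\rangle$ on $\cM_\B$, which $F_\infty$ multiplies by $-1$. The pairing $(2\pi i)^{-3}\langle-,-\rangle$ is rational on $\cM_{\dR}$.
\item The involution $F_\infty$ is right translation by $\iota$, acting trivially on the fibre $V_\mu$ of the local system $G(\QQ)\backslash(G(\AA)/K\times V_\mu)$. Indeed, $\iota$ sends a period matrix $Z$ to $\overline Z$, and the abelian surface at $\overline Z$ is the complex conjugate of that at $Z$, with the same lattice.
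\end{itemize}

If $\chi$ is quadratic, then $\chi\circ\nu$ is a locally constant function on $Y_G$. Multiplication by it identifies the realisations for $\Pi$ and $\Pi\otimes\chi$ over $\Qb$, and multiplies $F_\infty$ by $\chi(-1)$. So Conjecture \ref{conj:deligne} is invariant under quadratic twists. We choose the isometric embeddings for $\Pi\otimes\chi$ so that this identification respects the $\eta_i$.

\subsection{Periods}

Let $\omega_i\in\CC\eta_i$ map to a non-zero $E$-rational vector in the corresponding graded piece of $\cM_{\dR}$. Then $\omega_1\wedge\omega_2$ is a rational generator of $\det F^2\cM_{\dR}$. Let $\gamma_1^\pm,\gamma_2^\pm$ be a basis of the $\pm$ eigenspace of $F_\infty$ on the dual $\cM_\B^\vee$. We define
\[ \Delta^\pm=\det\bigl(\gamma_j^\pm(\omega_i)\bigr),\qquad q_i=|\langle\omega_i,\overline{\omega}_i\rangle|. \]

\begin{lemma}\label{lem:periods}
The numbers $\Delta^\pm$ are real, $c^\pm\sim\pi^{-6}\Delta^{\mp}$, and $\Delta^+\Delta^-\sim q_1q_2$.
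\end{lemma}

\begin{proof}
The composite of $F_\infty$ and complex conjugation fixes $\cM_{\dR}$ and preserves each Hodge component, so $F_\infty\omega_i=\overline\omega_i$. Hence the $\gamma^+_j(\omega_i)$ are real and the $\gamma_j^-(\omega_i)$ are purely imaginary.

The functionals $(2\pi i)^{-3}\langle-,\omega_i\rangle$ compute rational determinants on $\cM_{\dR}/F^2$, and the pairing identifies $\cM_\B^\pm$ with $(\cM_\B^\vee)^\mp$. This gives the second claim.

Finally, write $\omega_i=\omega_i^++\omega_i^-$ according to the eigenspaces of $F_\infty$. Both eigenspaces are isotropic, and so is $F^2$. Therefore $\langle\omega_i,F_\infty\omega_j\rangle=-2\langle\omega_i^+,\omega_j^-\rangle$. The matrix on the left is diagonal, and the determinant of the matrix on the right is $\sim\Delta^+\Delta^-$.
\end{proof}

\section{A pairing on Betti cohomology}\label{sect:betti}

In this section we construct algebraic elements of $(\cM_\B^\vee)^-$, and give a criterion for them to distinguish $\eta_1$ from $\eta_2$.

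\subsection{Modular symbols}

Let $\xi$ be a finite-order character of $\QQ^\times\backslash\AA^\times$. For a cusp form $\phi$ on $G$, put
\[ \cP(\phi)=\int_{[M]}\phi(m)\,\xi(t(m))\,|t(m)|^r\,dm. \]
This converges by rapid decay. For holomorphic $\phi$ it is a value of a twisted Koecher--Maass series.

The tower $Y_M=[M]/K_M$ has real dimension 3. It is oriented by a generator $x_M$ of $\wedge^3\fp_M$, and at each level it maps properly to $Y_G$ \cite{As}. Consider the Cartan product
\[ y_M=(e')^r(e\wedge e')^{\mu_2}\in V_\mu. \]
We have $(my,y_M)=t(m)^r(y,y_M)$ for $y\in V_\mu$. So pairing with $y_M$, followed by multiplication by the locally constant function $\xi(t)|t|^rt_\infty^{-r}$, is a morphism of local systems $\cV_\mu\to\Qb$ on $Y_M$.

For $v\in\Pi_\f$ and $\gamma\in\cM_\B\otimes\CC$, let $z_v(\gamma)$ be the integral over $Y_M$ of the image of $\gamma(v)$ under this morphism. We normalise it by a rational Haar measure on $M(\AA_\f)$, so that it is independent of the level. Right translation by $\iota$ reverses the orientation of $Y_M$ and preserves our morphism of local systems. Hence
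\begin{equation}\label{eq:minus}
z_v\in(\cM_\B^\vee)^-\otimes\Qb\qquad\text{for algebraic $v$.}
\end{equation}

Rapidly decreasing forms compute cohomology with compact support \cite{Bo}. So, for a suitable Haar measure on $M(\RR)$, we have
\[ z_v(\eta_i)=\cP(\phi_i^\circ\otimes v),\qquad \phi_i^\circ=\mathbf c_i(x_M\otimes y_M)\in D_i. \]

\begin{lemma}\label{lem:factor}
There are continuous linear forms $\ell_i$ on the smooth vectors of $\Pi_{i,\infty}$, depending only on the weight and on $\xi_\infty$, such that $\cP(\phi_\infty\otimes v)=\ell_i(\phi_\infty)z_v(\eta_i)$ on $\Pi_i$.
\end{lemma}

\begin{proof}
For fixed $v$, the left side is a continuous form in $\phi_\infty$ which transforms by a fixed character of $M(\RR)$. Since $\iota\in M(\RR)$, any such form is determined by its restriction to $D_i$. By Proposition \ref{prop:archM} below, it is determined by its value at $\phi_i^\circ$. Let $\ell_i$ be the form of this kind with $\ell_i(\phi_i^\circ)=1$ if there is one, and $0$ otherwise.
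\end{proof}

\subsection{Fourier expansions}

Fix a non-trivial character $\psi$ of $\QQ\backslash\AA$. For $S\in\Sym_2(\QQ)$ let $\phi_S$ be the Fourier coefficient of $\phi$ along $N$ for the character $\psi_S(x)=\psi(\tr Sx)$. The group $M$ acts on the indices on the right, by $S\cdot m=\nu^{-1}\,{}^t\!ASA$.

Let $S_0$ be positive definite, with $-\det S_0\in d\,\QQ^{\times2}$, and let $\chi$ be the quadratic character of $\QQ(\sqrt d)$. The stabiliser $M_0\subset M$ of $S_0$ has identity component $T=\QQ(\sqrt d)^\times/\QQ^\times$, and $t$ identifies $M_0/T$ with $\{\pm1\}$. The \emph{special Bessel period} for $\QQ(\sqrt d)$ is
\[ B(\phi)=\int_{[T]}\phi_{S_0}(m)\,dm. \]

Choose a prime $p_0$ at which $S_0$ is anisotropic. Let $\cU\subset\Sym_2(\AA_\f)$ be the open set of matrices which are anisotropic at $p_0$.

\begin{lemma}\label{lem:conv}
Let $\phi$ be a smooth vector in a cuspidal representation, and $\mathcal C\subset\cU$ a compact set. If $r>\tfrac32$, then
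\[ \int_{[M]}\ \sum_{S\,:\,S\cdot m_\f\in\mathcal C}|\phi_S(m)|\,|t(m)|^r\,dm<\infty. \]
\end{lemma}

\begin{proof}
For each integer $a\ge1$ there is $\mathcal D\in U(\mathfrak n)$ with $(\mathcal D\phi)_S(m)=(1+\|S\cdot m_\infty\|^2)^a\phi_S(m)$. The function $\mathcal D\phi$ is bounded. By Parseval and Cauchy--Schwarz, the inner sum is therefore $O(\Sigma(m)^{1/2})$, where
\[ \Sigma(m)=\sum_{S\,:\,S\cdot m_\f\in\mathcal C}(1+\|S\cdot m_\infty\|^2)^{-2a}. \]
By reduction theory we may take $m=(t,\diag(y,1))\,m_0$, where $t,y$ are positive reals, $y$ is bounded below, and $m_0$ lies in a fixed compact subset of $M(\AA)$. The matrices $S=\stbt{s_1}{s_2}{s_2}{s_3}$ in the sum then lie in a fixed lattice, and $\|S\cdot m_\infty\|\asymp t\,\|(ys_1,s_2,y^{-1}s_3)\|$. Moreover $s_1\ne0$, since $S$ is anisotropic. Summing over $s_1$, $s_2$, $s_3$ separately gives
\[ \Sigma(m)\ll(ty)^{-1}(1+ty)^{-a'}\,(1+t^{-1})\,(1+yt^{-1})\ll t^{-3}(1+t)^{2-a'}, \]
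where $a'\to\infty$ with $a$. As $[M^1]$ has finite volume, the lemma follows.
\end{proof}

\subsection{Linear independence}

\begin{proposition}\label{prop:indep}
Suppose that $k_2\ge5$, and that $B$ is non-zero on $\Pi_1$ and zero on $\Pi_2$. Then $\xi$ can be chosen so that:
\begin{enumerate}[(1)]
\item the linear form $v\mapsto z_v(\eta_1)$ is not a multiple of $v\mapsto z_v(\eta_2)$;
\item $\cP$ is non-zero on both $\Pi_1$ and $\Pi_1\otimes\chi$.
\end{enumerate}
\end{proposition}

\begin{proof}
The function $m\mapsto B(m\phi)$ on $M_0(\AA)$ factors through the compact group $\{\pm1\}\backslash\prod_v\{\pm1\}$. Every character of this group is the restriction of a finite-order character of $\QQ^\times\backslash\AA^\times$. So we can choose $\xi$ such that
\[ B^\xi(\phi)=\int_{[M_0]}\phi_{S_0}(m)\xi(t(m))\,dm \]
is non-zero on $\Pi_1$. It is zero on $\Pi_2$. The multiplier of a similitude of $S_0$ is a norm from $\QQ(\sqrt d)$, locally as well as globally, so $\chi\circ\nu$ is trivial on $M_0(\AA)$. Hence $B^\xi$ is also non-zero on $\Pi_1\otimes\chi$.

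Let $\phi=\phi_\infty\otimes v$ and $\Phi\in C_c^\infty(\cU)$. Integrating $v$ over $N(\AA_\f)$ against the Fourier transform of $\Phi$ gives a vector $v_\Phi$ with $(\phi_\infty\otimes v_\Phi)_S(m)=\Phi(S\cdot m_\f)\phi_S(m)$. Thus
\[ \cP(\phi_\infty\otimes v_\Phi)=\int_{[M]}\sum_S\Phi(S\cdot m_\f)\,\phi_S(m)\,\xi(t(m))|t(m)|^r\,dm. \]
Since $r\ge2$, Lemma \ref{lem:conv} shows that the right side makes sense for every bounded Borel function $\Phi$ of compact support, and defines a complex Radon measure $\mathbf m_\phi$ on $\cU$. This measure is determined by its values on $C_c^\infty(\cU)$.

Consider the Borel set $\mathcal O=S_0\cdot M(\AA_\f)$. If a rational matrix $S$ lies in $\mathcal O$, then $\det S/\det S_0$ is a square at every prime, hence a rational square, and so $S\in S_0\cdot M(\QQ)$. For $\Phi$ vanishing outside $\mathcal O$ we can therefore unfold:
\[ \mathbf m_\phi(\Phi)=\int_{M_0(\AA)\backslash M(\AA)}\Phi(S_0\cdot m_\f)\,B^\xi(m\phi)\,\xi(t(m))|t(m)|^r\,dm. \]
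In particular $\mathbf m_\phi|_{\mathcal O}=0$ for every $\phi$ in $\Pi_2$.

Now take $\phi$ in $\Pi_1$ or $\Pi_1\otimes\chi$ with $B^\xi(\phi)\ne0$. Let $\Phi$ be the indicator function of $S_0\cdot K_0$, where $K_0\subset M(\AA_\f)$ is a compact open subgroup fixing $v$ and killed by $\xi\circ t$. Apply to $\phi_\infty$ the archimedean analogue of $v\mapsto v_\Phi$, using a non-negative bump function $\Phi_\infty$ concentrated near $S_0$. This inserts a factor $\Phi_\infty(S_0\cdot m_\infty)$ in the integral. The orbit map identifies $M_0(\RR)\backslash M(\RR)$ with an open subset of $\Sym_2(\RR)$, so the rest of the integrand is close to $B^\xi(\phi)$ on the support. We obtain a vector $\phi$ with $\mathbf m_\phi|_{\mathcal O}\ne0$. This proves (2).

If (1) failed, then for this vector $\phi=\phi_\infty\otimes v$ in $\Pi_1$, Lemma \ref{lem:factor} would make $\mathbf m_\phi$ a multiple of $\mathbf m_{\phi_2^\circ\otimes v}$. Restricting to $\mathcal O$ gives a contradiction.
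\end{proof}

\section{Theta lifts to $\Mp_4$}

\subsection{Generalities}

For $a\in\QQ^\times$ we write $\psi_a(x)=\psi(ax)$, and $\chi_a$ for the character of $\QQ(\sqrt a)$. In $\Mp_4$ we write $n(b)$, for $b\in\Sym_2$, for the elements of the Siegel unipotent radical, and $l(A)$, for $A\in\SL_2$, for those of the derived group of the Siegel Levi. The cover splits uniquely over both groups. We write $F_S$ for the Fourier coefficients of a cusp form $F$ along the $n(b)$. A genuine representation is called \emph{$\psi_a$-generic} if it has a non-zero Whittaker functional (locally), or Whittaker coefficient (globally), for the character
\[ n(b)\,l\stbt1x01\mapsto\psi(x+ab_{22}). \]

The Weil representation $\omega_\psi$ of $\Mp_4\times G$ on $\cS(V^2)$ satisfies
\[ n(b)\varphi(x)=\psi(\tr bQ(x))\varphi(x),\qquad l(A)\varphi(x)=\varphi(xA),\qquad h\varphi(x)=\varphi(h^{-1}x), \]
where $Q(x)=\half((x_i,x_j))$. For a cusp form $\phi$ on $G$ put
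\[ \theta_\psi(\varphi,\phi)(g)=\int_{[G]}\sum_{x\in V(\QQ)^2}(\omega_\psi(g,h)\varphi)(x)\,\phi(h)\,dh. \]
We write $\Theta_\psi(\Xi)$ for the span of these functions as $\phi$ runs through a cuspidal representation $\Xi$. We collect the known results that we need.

\begin{theorem}\label{thm:theta}
Let $\Xi$ be a quadratic twist of $\Pi_1$ or $\Pi_2$.
\begin{enumerate}[(i)]
\item For each place $v$ there is a unique irreducible genuine representation $\theta_\psi(\Xi_v)$ receiving a non-zero $G(\QQ_v)$-invariant, $\Mp_4(\QQ_v)$-equivariant map from $\omega_{\psi,v}\otimes\Xi_v$. The map is unique up to scalars. The representation $\theta_\psi(\Xi_v)$ determines $\Xi_v$; it is tempered, and $\psi$-generic if $\Xi_v$ is generic. If $\Xi_v$ is unramified, then $\theta_{\psi_a}(\Xi_v\otimes\chi_a)=\theta_\psi(\Xi_v)$.
\item The representations $\theta_\psi(\Pi_{1,\infty})$ and $\theta_\psi(\Pi_{2,\infty})$ are the two generic discrete series with parameters $(\lambda_2,-\lambda_1)$ and $(\lambda_1,-\lambda_2)$, in some order. Replacing $\psi$ by $\psi_a$ preserves the order if $a>0$, and reverses it if $a<0$.
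\item $\Theta_\psi(\Xi)\ne0$ if and only if $L(\Xi,\half)\ne0$. In that case it is cuspidal and isomorphic to $\bigotimes_v\theta_\psi(\Xi_v)$. For factorisable data and a large finite set of places $\Sigma$, we have, up to a fixed constant,
\[ \|\theta_\psi(\varphi,\phi)\|^2=\frac{L^\Sigma(\Xi,\half)}{\zeta^\Sigma(2)\zeta^\Sigma(4)}\prod_{v\in\Sigma}Z_v,\qquad Z_v=\int_{G(\QQ_v)}(h\varphi_v,\varphi_v)(h\phi_v,\phi_v)\,dh, \]
where the measures give $G(\ZZ_p)$ volume 1.
\item A tempered $\psi$-generic cuspidal representation of $\Mp_4(\AA)$ is the $\psi$-theta lift of a globally generic cuspidal representation of $G(\AA)$. For a non-square $d$, the representation $\Theta_\psi(\Xi)$ is $\psi_d$-generic if and only if $\Xi$ has a non-zero special Bessel period for $\QQ(\sqrt d)$.
\item If $\varepsilon(\Xi,\half)=+1$, then $\bigotimes_v\theta_\psi(\Xi_v)$ occurs in the cuspidal spectrum with multiplicity one.
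\end{enumerate}
\end{theorem}

\begin{proof}
For (i) see \cite{AB,GS,GT}. For (ii), Adams and Barbasch \cite{AB} match the parameter $(\alpha;\beta)$ for $\SO(3,2)$ with $(\alpha,-\beta)$, for one sign of $\psi_\infty$; changing the sign replaces the lift by its contragredient, which has parameter $(\beta,-\alpha)$. Part (iii) is the Rallis inner product formula and the resulting non-vanishing criterion \cite{GQT,Ya}; see \cite[\S2]{FM1} for the formulation with $\SO(V)$. Part (iv) is due to Furusawa \cite{Fu}; the lift to $G$ is cuspidal because temperedness forces the lift to $\SO_3$ to vanish. Part (v) is the multiplicity formula of Gan and Ichino \cite[Theorem 1.4]{GI}, whose hypothesis on non-split orthogonal groups is supplied by \cite{Is}, together with the fact that tempered discrete representations are cuspidal.
\end{proof}

\subsection{Whittaker coefficients}\label{sect:whittaker}

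We need to know that certain theta lifts are non-zero. We deduce this from the following statement.

\begin{proposition}\label{prop:generic}
Let $\sigma$ be a genuine cuspidal representation of $\Mp_4(\AA)$ whose local components are all tempered and generic. Then $\sigma$ is $\psi_a$-generic for some $a\in\QQ^\times$.
\end{proposition}

The proof uses Fourier--Jacobi coefficients. These are forms on the linear group $\SL_2$, where global genericity is a local condition. Let $\cH$ be the unipotent radical of the Klingen parabolic. It is a Heisenberg group, generated by the $l\stbt1x01$ and the $n\stbt zyy0$, and its centre $Z$ is given by the coordinate $z$. Let $G_1\cong\SL_2$ be the derived group of the Klingen Levi, $N_1=\{n\stbt000w\}$, and $B_1\supset N_1$ the corresponding Borel subgroup of $G_1$. For $m\in\QQ^\times$, let $\omega_m$ be the Weil representation of $\cH\rtimes\widetilde G_1$ on Schwartz functions of one variable $s$, in which $l\stbt1x01$ acts by translation and $n\stbt zyyw$ by $\psi_m(z+2sy+s^2w)$.

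\begin{lemma}\label{lem:FJ}
Let $\sigma_p$ be a direct summand of a genuine principal series of $\Mp_4(\QQ_p)$ induced from a unitary character. Then every irreducible unitary quotient $\tau_p$ of the $G_1(\QQ_p)$-module $(\sigma_p\otimes\overline\omega_m)_{\cH}$ is $\psi_{-m}$-generic.
\end{lemma}

\begin{proof}
We may replace $\sigma_p$ by the full principal series. Write it as induced from the Siegel parabolic, from a unitary principal series $\varrho$ of $\GL_2$ twisted by a genuine unitary character. The group $\cH G_1$ has two orbits on the Lagrangian planes. On the closed orbit $Z$ acts trivially, so this orbit contributes nothing. A point of the open orbit has stabiliser $XB_1$, where $X=\{n\stbt0yy0\}$. This stabiliser acts on $\varrho$ through the mirabolic subgroup of $\GL_2$, with $X$ mapping onto the unipotent radical and $N_1$ acting trivially. So our module is the unnormalised induction from $B_1$ of
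\[ (\varrho\otimes\overline\omega_m)_X\otimes|\cdot|^{3/2}\otimes|\cdot|^{-1}, \]
up to a unitary character. Here $|\cdot|^{3/2}$ comes from the modulus of the Siegel parabolic, and $|\cdot|^{-1}$ from integrating over $X\backslash\cH$.

Filter $\overline\omega_m=\cS(\QQ_p)$ by the subspace $\cS(\QQ_p^\times)$. Over a point $s\ne0$, the fibre of the $X$-coinvariants is the Whittaker line of $\varrho$, and $N_1$ acts on it by $\psi(-ms^2w)$. The torus of $B_1$ permutes these points simply transitively. So $\cS(\QQ_p^\times)$ contributes the submodule $\ind_{N_1}^{G_1}\psi_{-m}$, whose irreducible unitary quotients are $\psi_{-m}$-generic.

The fibre at $s=0$ is the Jacquet module $\varrho_X$, whose two characters have exponent $\half$, tensored with a character of exponent $\half$ from $\overline\omega_m$. It contributes two principal series of $\SL_2(\QQ_p)$ with normalised exponent $\half+\half+\tfrac32-1-1=\half$. These are irreducible, since reducibility occurs only at exponents $0$ and $\pm1$. So they are generic for every character.
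\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
Suppose that all Whittaker coefficients of $\sigma$ vanish. Expand the constant term of $F\in\sigma$ along $Z$, first along $\cH/Z$ and then along $N_1$. By cuspidality the result is a sum of Whittaker coefficients, so it is zero. It follows that
\begin{equation}\label{eq:isotropic}
F_S=0\quad\text{for all $F\in\sigma$ and all $S$ which represent zero over $\QQ$.}
\end{equation}
Let $\Sigma\ni\infty$ be a finite set of places outside which $\sigma_p$ is as in Lemma \ref{lem:FJ}. We work with smooth vectors.

\emph{Step 1: $\sigma$ has a non-zero Fourier coefficient of index $S$, with $-\det S\in\QQ_v^{\times2}$ for all $v\in\Sigma$.}
Let $v\in\Sigma$. Translating a Whittaker functional of $\sigma_v$ by the Weyl element of $G_1$ gives a non-zero functional $\lambda$ which transforms under $n\stbt zyy0$ by $\psi(\pm y)$. If $\lambda(x)\ne0$, the Fourier transform of $b\mapsto\lambda(n(b)x)$ is a non-zero distribution supported on the line $S_{11}=0$, $S_{12}=\pm\half$. This line lies in the open set where $-\det S\in\QQ_v^{\times2}$. So there is a test function $\Phi_v$, supported in that open set, such that
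\[ x_v=\int\widehat\Phi_v(b)\,n(b)x\,db\ne0. \]
Take a non-zero $F\in\sigma$ with components $x_v$ for $v\in\Sigma$. By weak approximation, after translating away from $\Sigma$ we may assume $F(1)\ne0$. Then $F_S(1)\ne0$ for some $S$, and this $S$ lies in the support of every $\Phi_v$. After a rational change of basis we have $S=\diag(m,m')$, with $m'\in-m\,\QQ_v^{\times2}$ for all $v\in\Sigma$.

\emph{Step 2: passage to $\SL_2$.}
For $F\in\sigma$ and $\varphi\in\cS(\AA)$, let $\vartheta_\varphi$ be the theta series for $\omega_m$, and put
\[ F^\varphi(g)=\int_{[\cH]}F(hg)\overline{\vartheta_\varphi(hg)}\,dh. \]
Both factors are genuine, so this is a function on $[G_1]$, and it is rapidly decreasing. Unfolding the theta series shows that its $\psi_c$-Fourier coefficient at the identity is
\[ \int_\AA F_{\diag(m,c)}\bigl(l\stbt1x01\bigr)\overline{\varphi(x)}\,dx. \]
By \eqref{eq:isotropic} this always vanishes for $c=0$ and $c=-m$. By Step 1 it does not always vanish for $c=m'$. Since $[N_1]$ is compact, the vanishing of a given Fourier coefficient is a closed condition in $L^2$. So the closed span of the $F^\varphi$ contains an irreducible cuspidal representation $\tau$ on which the $\psi_{m'}$-coefficient is non-zero and the $\psi_{-m}$-coefficient is zero.

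\emph{Step 3: the contradiction.}
Every $\tau_v$ is $\psi_{-m}$-generic. For $v\in\Sigma$ this holds because $\tau_v$ is $\psi_{m'}$-generic, and for $v\notin\Sigma$ it is Lemma \ref{lem:FJ}. Now $\tau$ occurs in the restriction of a cuspidal representation $\widetilde\tau$ of $\GL_2(\AA)$ \cite{LL}. The restrictions of the forms in $\widetilde\tau$ also contain an irreducible $\tau'$ with non-zero $\psi_{-m}$-coefficient. For each $v$, both $\tau_v$ and $\tau'_v$ are the unique $\psi_{-m}$-generic constituent of $\widetilde\tau_v$. By multiplicity one for $\SL_2$ \cite{Ra} we have $\tau=\tau'$, contradicting Step 2.
\end{proof}

\subsection{Choosing the twists}

\begin{proposition}\label{prop:twists}
Suppose that a quadratic twist of $\Pi$ has root number $+1$. After replacing $\Pi$ by a quadratic twist, we can find $\psi$ and a rational number $d<0$ such that, with $\chi=\chi_d$,
\begin{equation}\label{eq:exchange}
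\Theta_\psi(\Pi_i)=\Theta_{\psi_d}(\Pi_{3-i}\otimes\chi)\ne0\qquad(i=1,2).
\end{equation}
In particular $L_+=L(\Pi,\half)$ and $L_-=L(\Pi\otimes\chi,\half)$ are non-zero. Moreover, the special Bessel period for $\QQ(\sqrt d)$ is non-zero on $\Pi_1$ and zero on $\Pi_2$.
\end{proposition}

\begin{proof}
Roman numerals refer to Theorem \ref{thm:theta}. We may assume $\varepsilon(\Pi,\half)=+1$. By (v), the representations $\sigma_i=\bigotimes_v\theta_\psi(\Pi_{i,v})$ are cuspidal. They have the same finite part, and Proposition \ref{prop:generic} applies to both, by (i) and (ii).

Suppose $\sigma_i$ is $\psi_a$-generic. By (iv) it is the $\psi_a$-lift of a globally generic cuspidal representation. This is nearly equivalent to $\Pi_2\otimes\chi_a$ by (i), and hence equal to it. By (ii), we must have $a>0$ if $i=2$, and $a<0$ if $i=1$.

So there are $a>0>b$ with $\sigma_2=\Theta_{\psi_a}(\Pi_2\otimes\chi_a)$ and $\sigma_1=\Theta_{\psi_b}(\Pi_2\otimes\chi_b)$. By (iii), the central values for $\chi_a$ and $\chi_b$ are non-zero, and so $\Theta_{\psi_a}(\Pi_1\otimes\chi_a)$ and $\Theta_{\psi_b}(\Pi_1\otimes\chi_b)$ are non-zero. By (ii) and multiplicity one, they equal $\sigma_1$ and $\sigma_2$ respectively. Replacing $(\Pi,\psi)$ by $(\Pi\otimes\chi_a,\psi_a)$ and setting $d=b/a$ gives \eqref{eq:exchange}. For the new $\psi$, the representation $\sigma_1$ is $\psi_d$-generic, and $\sigma_2$ is not, by the previous paragraph. The last assertion now follows from (iv).
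\end{proof}

From now on we assume the hypotheses of Theorem \ref{thm:main}. We fix $\Pi$, $\psi$ and $d$ as in Proposition \ref{prop:twists}, and $\xi$ as in Proposition \ref{prop:indep}.

\section{The ratio of Deligne's periods}

We write $\sigma_i=\sigma_{i,\infty}\otimes\sigma_\f$ for the representation \eqref{eq:exchange}. Primes denote the objects attached to $\Pi'=\Pi\otimes\chi$ and $\psi'=\psi_d$.

\subsection{Modular symbols as Fourier coefficients}

Let $x_0=(e,e')\in V^2$ and $S_1=Q(x_0)=\half\stbt0110$. For $F\in\sigma_i$, define
\[ \mathcal Q(F)=\int_{\QQ^\times\backslash\AA^\times}F_{S_1}\bigl(l(\diag(t,t^{-1}))\bigr)\,\xi(t)|t|^r\,d^\times t, \]
where the Fourier coefficient is always taken with respect to $\psi$.

\begin{lemma}\label{lem:unfold}
This integral converges, and
\[ \mathcal Q(\theta_\psi(\varphi,\phi))=\int_{M^1(\AA)\backslash G(\AA)}\varphi(h^{-1}x_0)\,\cP(h\phi)\,dh. \]
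The same formula holds for $\theta_{\psi'}$, with $x_0$ replaced by $x_0'=(e,d^{-1}e')$.
\end{lemma}

\begin{proof}
By Witt's theorem, the rational solutions of $Q(x)=S_1$ form one $G(\QQ)$-orbit, and the stabiliser of $x_0$ is $M^1$. Also $x_0\diag(t,t^{-1})=tx_0$, where on the right $t$ is regarded as a central element of $M$. Hence
\[ \theta_\psi(\varphi,\phi)_{S_1}\bigl(l(\diag(t,t^{-1}))\bigr)=\int_{M^1(\AA)\backslash G(\AA)}\varphi(h^{-1}x_0)\int_{[M^1]}\phi(mth)\,dm\,dh. \]
Now integrate over $t$. The triple integral converges absolutely: the orbit of $x_0$ is closed, $\varphi$ is a Schwartz function, and $\int_{[M]}|\phi(mh)||t(m)|^r\,dm$ has moderate growth in $h$. For $\psi'$ the equation is $dQ(x)=S_1$, and $x_0'$ is a solution with the same properties.
\end{proof}

By Lemma \ref{lem:factor}, for factorisable data in $\Pi_i$ this becomes
\begin{equation}\label{eq:unfolded}
\mathcal Q(\theta_\psi(\varphi,\phi_\infty\otimes v))=I_i(\varphi_\infty,\phi_\infty)\cdot z_{\varphi_\f\star v}(\eta_i).
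\end{equation}
Here $I_i$ is the archimedean integral formed with $\ell_i$, and $\varphi_\f\star v=\int\varphi_\f(h^{-1}x_0)\,hv\,dh$. The latter is a finite sum, well-defined in the $M^1(\AA_\f)$-coinvariants of $\Pi_\f$, through which $v\mapsto z_v$ factors. It does not depend on $i$, and it is algebraic if $\varphi_\f$ and $v$ are. Taking $\varphi$ concentrated near $x_0$ shows that every coinvariant has the form $\varphi_\f\star v$, and that $I_i\ne0$ if $\ell_i\ne0$.

So $\mathcal Q$ is non-zero on the theta lift of any of our four representations if and only if $\cP$ is non-zero on the representation itself. By Proposition \ref{prop:indep}(2), $\mathcal Q$ is non-zero on $\sigma_1=\Theta_\psi(\Pi_1)$ and on $\sigma_2=\Theta_{\psi'}(\Pi_1')$. Reading \eqref{eq:exchange} in the other direction, $\cP$ is non-zero on $\Pi_2$ and on $\Pi_2'$. Together with Proposition \ref{prop:indep}(1), this proves:

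\begin{corollary}\label{cor:span}
The linear forms $v\mapsto z_v(\eta_1)$ and $v\mapsto z_v(\eta_2)$ are linearly independent.\qed
\end{corollary}

\subsection{Comparing the two lifts}

\begin{theorem}\label{thm:ratio}
We have $\Delta^-/\Delta^+\sim L_+/L_-$.
\end{theorem}

\begin{proof}
\emph{Normalisations.} The $\Qb$-valued Schwartz functions give $\Qb$-structures on $\omega_{\psi,\f}$ and $\omega_{\psi',\f}$. By Theorem \ref{thm:theta}(i), each of these induces a $\Qb$-structure on $\sigma_\f$. The two are proportional, since $\sigma_\f$ is irreducible and admissible. So we may fix a $\Qb$-structure on $\sigma_\f$, an invariant inner product which is algebraic on it, and equivariant surjections defined over $\Qb$
\[ \theta_\f:\omega_{\psi,\f}\otimes\Pi_\f\to\sigma_\f,\qquad\theta'_\f:\omega_{\psi',\f}\otimes\Pi'_\f\to\sigma_\f. \]
We also fix inner products on the $\sigma_{i,\infty}$, and surjections of Harish-Chandra modules
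\[ \theta_{i,\infty}:\omega_{\psi,\infty}\otimes\Pi_{i,\infty}\to\sigma_{i,\infty},\qquad\theta'_{i,\infty}:\omega_{\psi',\infty}\otimes\Pi_{i,\infty}\to\sigma_{3-i,\infty}. \]
Call a quantity \emph{archimedean} if it depends only on the weight, on $\psi_\infty$, $\xi_\infty$ and $d$, and on these last choices.

Embed each $\sigma_{i,\infty}\otimes\sigma_\f$ isometrically in the space of cusp forms. By the uniqueness in Theorem \ref{thm:theta}(i), the global theta lifts on $\Pi_i$ and $\Pi_i'$ are
\[ \kappa_i\,\theta_{i,\infty}\otimes\theta_\f\qquad\text{and}\qquad\kappa_i'\,\theta'_{i,\infty}\otimes\theta'_\f \]
for some $\kappa_i,\kappa_i'\in\CC^\times$. Apply Theorem \ref{thm:theta}(iii) to fixed archimedean data and algebraic finite data with non-zero lift. The integrals $Z_p$ are algebraic, by Lemma \ref{lem:finite}. So
\begin{equation}\label{eq:kappa}
|\kappa_i|^2\sim C_iL_+,\qquad|\kappa'_i|^2\sim C_i'L_-,
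\end{equation}
with archimedean constants $C_i$, $C_i'$.

\emph{Factorising $\mathcal Q$.} Since $z_v(\eta_i)$ is not identically zero, \eqref{eq:unfolded} shows that $I_i=\beta_i\circ\theta_{i,\infty}$ for a non-zero linear form $\beta_i$ on $\sigma_{i,\infty}$. This equation determines $\beta_i$, so $\beta_i$ is archimedean. It follows that $\mathcal Q=\beta_i\otimes\mathcal Q_i$ on $\sigma_i$, where $\mathcal Q_i$ is a linear form on $\sigma_\f$ with
\begin{equation}\label{eq:first}
z_{\varphi_\f\star v}(\eta_i)=\kappa_i\,\mathcal Q_i(\theta_\f(\varphi_\f,v)).
\end{equation}
In the same way $I_i'=\beta_i'\circ\theta'_{i,\infty}$, and $\beta_i'$ is the archimedean factor in a second factorisation of $\mathcal Q$ on $\sigma_{3-i}$. So $\beta_{3-i}=b_i\beta_i'$ for a non-zero archimedean constant $b_i$, and
\begin{equation}\label{eq:second}
z'_{\varphi_\f\star'v'}(\eta'_i)=b_i\kappa_i'\,\mathcal Q_{3-i}(\theta'_\f(\varphi_\f,v')).
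\end{equation}

\emph{Taking determinants.} By Corollary \ref{cor:span} and \eqref{eq:first}, $\mathcal Q_1$ and $\mathcal Q_2$ are linearly independent. Choose algebraic $s_1,s_2\in\sigma_\f$ with $\delta=\det(\mathcal Q_i(s_j))\ne0$. Lifting the $s_j$ through $\theta_\f$ and through $\theta_\f'$, we obtain from \eqref{eq:first} and \eqref{eq:second} algebraic vectors $v_j\in\Pi_\f$ and $v'_j\in\Pi'_\f$ with
\[ \det\bigl(z_{v_j}(\eta_i)\bigr)=\kappa_1\kappa_2\,\delta,\qquad\det\bigl(z'_{v'_j}(\eta'_i)\bigr)=-b_1b_2\,\kappa_1'\kappa_2'\,\delta. \]
By \eqref{eq:minus}, the $z_{v_j}$ form a basis of $(\cM_\B^\vee)^-\otimes\Qb$. Twisting by the odd character $\chi$ identifies $\eta_i'$ with $\eta_i$, and the $z'_{v_j'}$ with a basis of $(\cM_\B^\vee)^+\otimes\Qb$. So the ratio of the two determinants is $\sim\Delta^-/\Delta^+$. The numbers $\Delta^\pm$ and $L_\pm$ are real. Taking absolute values and using \eqref{eq:kappa}, we obtain
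\begin{equation}\label{eq:withC}
\Delta^-/\Delta^+\sim C\cdot L_+/L_-
\end{equation}
for an archimedean constant $C$.

\emph{The constant.} Conjugation by a rational symplectic similitude of multiplier $d$ interchanges $\Theta_\psi$ and $\Theta_{\psi_d}$, since $\Theta_{\psi_a}$ depends only on $a$ modulo squares. So \eqref{eq:exchange} also holds with $\Pi$ and $\Pi'$ interchanged, for the same $\psi$ and $d$. Corollary \ref{cor:span} holds for $\Pi'$ with the same $\xi$, since the second determinant above is non-zero. We may therefore repeat the argument with $\Pi'$ in place of $\Pi$, keeping all the archimedean data. This gives $\Delta^+/\Delta^-\sim C\cdot L_-/L_+$, with the same $C$. Multiplying by \eqref{eq:withC} shows that $C^2$ is algebraic.
\end{proof}

\section{The product of Deligne's periods}

We now compute $q_1$ and $q_2$. Each involves the value $L(\ad\Pi,1)$ of the adjoint $L$-function, which cancels in the product. By temperedness, the finite Euler factors which we omit are algebraic and non-zero. In this section we take $\psi_\infty(x)=e^{2\pi ix}$; the non-vanishing of a special Bessel period does not depend on $\psi$.

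\subsection{The holomorphic period}

\begin{proposition}\label{prop:q1}
We have $q_1\sim\pi^{-1}L(\ad\Pi,1)/(L_+L_-)$.
\end{proposition}

\begin{proof}
Let $v\in\Pi_\f$ be algebraic and non-zero, and put $n=k_1+k_2-6$. The local system $\cV_\mu$ is a summand of $H^1(A)^{\otimes n}(n/2)$, where $A$ is the universal abelian surface. By the $q$-expansion principle, $\omega_1(v)$ is represented by $F(Z)\,(2\pi i\,dz)^{\otimes n}\otimes(2\pi i)^3dZ$, where $F$ is a holomorphic form of weight $(k_1,k_2)$ with algebraic Fourier coefficients. The Tate twist divides the Betti pairing by $(2\pi i)^n$. So
\[ q_1\sim\pi^{2n+6-n}\langle F,F\rangle=\pi^{k_1+k_2}\langle F,F\rangle, \]
where the Petersson norm is taken with the measure $(\det Y)^{-3}dX\,dY$. For this measure the threefold has volume $\sim\pi^3$. So an algebraic coordinate $\phi$ of the adelic form attached to $F$ has Tamagawa norm $\|\phi\|^2\sim\pi^{-3}\langle F,F\rangle$.

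Let $m_\infty\in M(\RR)$ be given by $A=S_0^{-1/2}$ and $\nu=1$, so that $S_0\cdot m_\infty=1_2$. The module $D_1$ is generated over $\mathfrak n$ by its minimal $K$-type, since $\mathfrak g=\mathfrak n+\mathfrak k+\fp^-$. So $B(m_\infty\,\cdot\,)$ is non-zero on that $K$-type. We can therefore choose a factorisable $v$ for which the $\SO(2)$-invariant coordinate $\phi$ has $B(m_\infty\phi)\ne0$. This period is $e^{-4\pi}$ times a finite algebraic combination of Fourier coefficients, so $B(m_\infty\phi)\sim e^{-4\pi}$.

The formula of Furusawa and Morimoto \cite[Theorem 1]{FM1} expresses $|B|^2$ as a ratio of $L$-values times local integrals $\alpha_v$. We give $T(\RR)$, and the maximal compact subgroup of each $T(\QQ_p)$, volume 1. Their Haar measure constant is then rational, and the $\alpha_p$ are algebraic by Lemma \ref{lem:finite}. The formula becomes
\begin{equation}\label{eq:FM}
\frac{|B(m_\infty\phi)|^2}{\|\phi\|^2}\sim\frac{\zeta(2)\zeta(4)}{L(\chi,1)}\cdot\frac{L_+L_-}{L(\ad\Pi,1)}\cdot\alpha_\infty,
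\end{equation}
where, after an algebraic change of variables, $\alpha_\infty$ is the integral over $N(\RR)$ of the normalised matrix coefficient of $\phi_\infty$ against $e^{-2\pi i\tr x}$.

On the minimal $K$-type, the matrix coefficients at $x\in N(\RR)$ are those of the inverse of $\det^{k_2}\otimes\Sym^{k_1-k_2}$, evaluated at $z=1-ix/2$. So the integrand is $P(z)(\det z)^{-k_1}e^{-2\pi i\tr x}$, where $P$ is homogeneous of degree $k_1-k_2$ with algebraic coefficients. Siegel's integral and integration by parts give
\[ \int_{y>0}e^{-\tr zy}\,P(\partial_y)(\det y)^{k_1-3/2}\,dy=\pi^{1/2}\Gamma(k_1)\Gamma(k_1-\half)\,P(z)(\det z)^{-k_1}. \]
The constant on the right is $\sim\pi$, and $P(\partial_y)(\det y)^{k_1-3/2}$ is homogeneous of degree $k_1+k_2-3$. Fourier inversion at $y=4\pi1_2$ now gives
\[ \alpha_\infty\sim\pi^3\cdot\pi^{-1}\cdot\pi^{k_1+k_2-3}e^{-8\pi}; \]
it is non-zero by \eqref{eq:FM}. Since $\zeta(2)\zeta(4)/L(\chi,1)\sim\pi^5$, substituting in \eqref{eq:FM} gives $\pi^{k_1+k_2+1}\langle F,F\rangle\sim L(\ad\Pi,1)/(L_+L_-)$.
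\end{proof}

\subsection{The generic period}

In this subsection $\Xi$ is a tempered, globally generic cuspidal representation of $G(\AA)$ with archimedean component $\Pi_{2,\infty}$. We allow $\Xi$ to be a Yoshida lift. In that case $\cM(\Xi)$ has rank 2, with basis $\eta_2,\overline\eta_2$, and $q_2(\Xi)$ is defined as before. Let $\Lambda(\Xi,s)=\Gamma_\CC(s+\lambda_1)\Gamma_\CC(s+\lambda_2)L(\Xi,s)$.

Let $\phi^W$ be a vector-valued form in $\Xi$, in the minimal $K$-type of $\overline D_2$, whose Whittaker function is the product of the standard archimedean function of \cite{LPSZ} and an algebraic finite one. Its class in coherent $H^2$ is $\Omega(\Xi)$ times a non-zero algebraic class, for some $\Omega(\Xi)\in\CC^\times$.

\begin{theorem}[{\cite[\S10.2]{LPSZ}}]\label{thm:LPSZ}
If $j_1,j_2$ are critical and $\rho_1,\rho_2$ are Dirichlet characters with $(-1)^{j_1}\rho_1(-1)\ne(-1)^{j_2}\rho_2(-1)$, then
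\[ \Lambda(\Xi\otimes\rho_1,j_1-\tfrac32)\,\Lambda(\Xi\otimes\rho_2,j_2-\tfrac32)\in\Qb\cdot\Omega(\Xi). \]
\end{theorem}

\begin{lemma}\label{lem:uniform}
There is a constant $C_\mu$, depending only on the weight, such that
\[ q_2(\Xi)\sim C_\mu\,\frac{|L(\Xi\otimes\rho_1,\half)L(\Xi\otimes\rho_2,\half)|^2}{L(\ad\Xi,1)} \]
whenever $\rho_1$ is even, $\rho_2$ is odd, and the numerator is non-zero.
\end{lemma}

\begin{proof}
We ignore constants depending only on the weight. The dual BGG complex \cite[Ch.~VI]{FC} identifies the $\Xi_\f$-part of coherent $H^2$ with the graded piece of $\cM(\Xi)_{\dR}$ spanned by $\overline\eta_2$, compatibly with rational structures and harmonic representatives. So $\phi^W/\Omega(\Xi)$ gives a class $\omega^*\in\CC\overline\omega_2$ which is algebraic in this graded piece. Then $\langle\omega_2,\omega^*\rangle\sim\pi^3$, whence $|\langle\omega^*,\overline{\omega^*}\rangle|\sim\pi^6/q_2(\Xi)$. On the other hand, this self-pairing is $\|\phi^W\|^2/|\Omega(\Xi)|^2$.

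The Lapid--Mao formula for $\GSp_4$, proved in \cite[Theorem 6.3]{FM2} (see also \cite{CI}), states that the Whittaker coefficient $W$ satisfies
\[ \frac{|W(\phi)|^2}{\|\phi\|^2}=2^{-a}\,\frac{\zeta^\Sigma(2)\zeta^\Sigma(4)}{L^\Sigma(\ad\Xi,1)}\prod_{v\in\Sigma}J_v, \]
where $a$ is an integer and $J_v$ is the regularised integral of the normalised matrix coefficient of $\phi_v$ against the generic character. For finite $v$ this is a finite sum, and so is algebraic on algebraic vectors. Hence $\|\phi^W\|^2$ is an algebraic multiple of $L(\ad\Xi,1)$. The lemma now follows from Theorem \ref{thm:LPSZ}.
\end{proof}

\begin{proposition}\label{prop:q2}
We have $C_\mu\sim\pi^5$. In particular $q_2\sim\pi^5(L_+L_-)^2/L(\ad\Pi,1)$.
\end{proposition}

\begin{proof}
Let $f$ and $g$ be newforms with trivial character, of weights $k=k_1+k_2-2$ and $\ell=k_1-k_2+2$. Let $\Xi$ be their generic Yoshida lift, so that $L(\Xi,s)=L(f,s)L(g,s)$ in the unitary normalisation. Put $A_f=\pi^k\langle f,f\rangle$ and $A_g=\pi^\ell\langle g,g\rangle$, where the Petersson norms are not divided by the volume.

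By Rohrlich's theorem \cite{Ro}, all but finitely many twists of $f$ and $g$ by characters of conductor a power of a given good prime have non-zero central value. So characters $\rho_1,\rho_2$ as in Lemma \ref{lem:uniform} exist. Shimura's results \cite{Sh1,Sh2} give
\begin{gather*}
|L(\Xi\otimes\rho_1,\half)L(\Xi\otimes\rho_2,\half)|\sim A_fA_g,\\
L(\ad\Xi,1)=L(\ad f,1)L(\ad g,1)L(f\times g,1)\sim\pi A_f\cdot\pi A_g\cdot\pi A_f.
\end{gather*}
Thus $q_2(\Xi)\sim C_\mu\pi^{-3}A_g$, and it remains to show that $q_2(\Xi)\sim\pi^2A_g$.

Let $\mathcal W$ be the weight 0 variation on the modular curve attached to the $(\ell-1)$-dimensional irreducible representation $W$ of $\PGL_2$, and let $\cM(g)$ be the $g$-part of its $H^1$. The computation at the start of the proof of Proposition \ref{prop:q1} shows that the invariant $q$ of $\cM(g)$ is $\sim A_g$. That of $\cM(g)(-1)$ is therefore $\sim\pi^2A_g$. Enlarging the real field $E$ if necessary, it suffices to construct a non-zero morphism of Betti--de Rham realisations $\cM(\Xi)\to\cM(g)(-1)$ over $E$. Such a morphism is automatically an isomorphism.

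In \S\ref{sect:archH} we exhibit a summand $\mathbf1\boxtimes W$ of $V_\mu|_H$. Pull back to the Shimura variety $Y_H$, project to this summand, and integrate along the fibres of the second projection. This gives a morphism of realisations
\[ H^3_c(Y_G,\cV_\mu)\longrightarrow H^3_c(Y_H,\mathbf1\boxtimes\mathcal W)\longrightarrow H^1_c(Y_{\PGL_2},\mathcal W)(-1). \]
Let $\phi_g$ be a holomorphic vector in the representation generated by $g$. The pairing of the image of $\eta_2(v)$ with the conjugate of the class of $\phi_g$ is a non-zero multiple of
\begin{equation}\label{eq:Hperiod}
\int_{[H]}\phi(h)\,\overline{\phi_g(h_2)}\,dh,
\end{equation}
where $\phi=\phi_H^\circ\otimes v$, and $\phi^\circ_H\in D_2$ is the vector defined in \S\ref{sect:archH}.

If arbitrary vectors are allowed, the period \eqref{eq:Hperiod} is not identically zero. Indeed, it is the residue at $s=1$ of Novodvorsky's integral for $L(\Xi\times g,s)=L(f\times g,s)L(g\times g,s)$, which has a pole there; see \cite{Le2,Sw}. Fixing suitable $E$-rational finite components, we obtain a non-zero map of Harish-Chandra modules for $H$,
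\[ D_2\oplus\overline D_2\longrightarrow\mathbf1\boxtimes(D_\ell^+\oplus D_\ell^-), \]
where $D^\pm_\ell$ are the holomorphic and antiholomorphic discrete series of weight $\ell$. It is non-zero on $D_2$, since $H(\RR)$ meets both components of $G(\RR)$. By Proposition \ref{prop:archH}, it sends $\phi_H^\circ$ to a non-zero lowest weight vector of $D_\ell^+$. So our morphism is non-zero.
\end{proof}

\subsection{Conclusions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:periods} and Propositions \ref{prop:q1} and \ref{prop:q2} give $\Delta^+\Delta^-\sim\pi^4L_+L_-$. With Theorem \ref{thm:ratio}, this gives $\Delta^\mp\sim\pi^2L_\pm$. By Lemma \ref{lem:periods} again,
\[ L_\pm\sim(2\pi i)^4\,c^\pm(\cM). \]
Now let $j$ be critical and $(-1)^j\rho(-1)=\pm$. Apply Theorem \ref{thm:LPSZ} to the pair of values $L(\Pi\otimes\rho,j-\tfrac32)$, $L_\mp$, and to the pair $L_\pm$, $L_\mp$. Dividing, and removing the $\Gamma$-factors, we obtain
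\[ L(\Pi\otimes\rho,j-\tfrac32)\in\Qb\cdot\pi^{2(j-2)}L_\pm=\Qb\cdot(2\pi i)^{2j}c^\pm(\cM).\qedhere \]
\end{proof}

The remaining two sections prove the local statements which we have used.

\section{Archimedean test vectors}\label{sect:arch}

\subsection{A model for the $K$-types}

Let $R=\CC[u_0,u_1,u_2]/(u_0^2+u_1^2+u_2^2)$. This is a graded integral domain, and $R_n$ is the irreducible representation of $\SO(3)$ of dimension $2n+1$. With $u_\pm=u_0\pm iu_2$, the $K_M$-weight vectors of $R_n$ are the $u_1^{n-j}u_\pm^j$. We write $(n;j)$ for the $K$-type $R_n$ on which $\SO(2)$ acts with weight $j$.

For $u\in R_1$ put $X^\pm(u)=u\wedge(w_1\pm iw_2)$, choosing the sign of $w_2$ so that these span $\fp^\pm=(1;\pm1)$. Then $\fp_M$ has basis
\begin{equation}\label{eq:pM}
X^+(u_k)+\epsilon_kX^-(u_k),\qquad(\epsilon_0,\epsilon_1,\epsilon_2)=(-1,1,-1).
\end{equation}

The minimal $K$-types of $D_1$ and $D_2$ are $\tau_1=(\mu_2;\mu_1+3)$ and $\tau_2=(n;\mu_2+1)$, where $n=\mu_1+2$. Each $\tau_i$ occurs once in $\wedge^3\fp\otimes V_\mu$, and $\mathbf c_i$ is the projection onto it \cite{VZ}. Its highest weight is a sum of extreme weights of the factors. So, up to a scalar, $\mathbf c_i$ is computed on Cartan products by applying the following projections to the factors and multiplying the results in $R$:
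\[
\begin{array}{c|ccc}
 & \wedge^3\fp & V & \wedge^2V\\ \hline
D_1 & \wedge^3\fp^+=(0;3) & (0;1) & \fp^+=(1;1)\\
D_2 & \wedge^2\fp^+\otimes\fp^-\to(2;1) & (1;0) & \fp^+=(1;1)
\end{array}
\]
The map to $(2;1)$ sends $X^+(u)\wedge X^+(u')\wedge X^-(u'')$ to $(u\times u')\,u''$, where $\times$ is the vector product.

Filter $D_i$ by the subspaces $U_{\le c}(\mathfrak g)\tau_i$. Then $\gr D_i$ is a module over the symmetric algebra of $\fp$, generated by $\tau_i$. On $\gr D_1$ the subspace $\fp^-$ acts as zero. By \cite[Theorem 5.3]{VZ}, every $K$-type of $D_2$ has the form
\[ (n+a+c;\ \mu_2+1+a+b-c),\qquad a,b,c\ge0. \]
This has two consequences in $\gr D_2$.
\begin{enumerate}[(R1)]
\item For $y\in\tau_2=R_n$, the element $X^-(x_1)\cdots X^-(x_c)\,y$ is a linear function of the product $x_1\cdots x_cy\in R_{n+c}$. We denote it by $[x_1\cdots x_cy]$.
\item We have $\sum_kX^+(u_k)[u_ky]=0$ for every homogeneous $y\in R$ of degree at least $n-1$.
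\end{enumerate}
Indeed, (R1) holds because lowering the $\SO(2)$-weight by $c$ raises the degree by at least $c$. For $y\in R_{n-1}$, (R2) holds because $R_{n-1}$ does not occur in $D_2$. The general case follows on applying elements of $\fp^-$.

\subsection{The Siegel Levi}

\begin{proposition}\label{prop:archM}
Let $\lambda$ be a $K_M$-invariant linear form on $D_i$ which transforms by a character of $\mathfrak m$. If $\lambda(\phi_i^\circ)=0$, then $\lambda=0$.
\end{proposition}

\begin{proof}
By \eqref{eq:pM}, the projection of $x_M$ is a non-zero constant if $i=1$, and a non-zero multiple of $\sum\epsilon_ku_k^2=2u_1^2$ if $i=2$. The projections of $e'=\half(u_1-w_1)$ and of $e\wedge e'=-\half u_1\wedge w_1$ are also non-zero multiples of powers of $u_1$. So $\phi_i^\circ$ spans the line of $K_M$-invariants in $\tau_i$, and $\lambda$ vanishes on $\tau_i$.

If $\lambda$ vanishes on step $c-1$ of the filtration, then it induces a $K_M$-invariant form on the degree $c$ part of $\gr D_i/\fp_M\gr D_i$. It suffices to show that this space has no $K_M$-invariants for $c\ge1$. On it we have $X^+(u_k)=-\epsilon_kX^-(u_k)$. For $i=1$ the space is therefore zero. For $i=2$ it is a quotient of $R_{n+c}$, by (R1), and (R2) becomes $[u_1^2y]=0$ for $y\in R_{n+c-2}$. The invariants of $R_{n+c}$ are spanned by $u_1^{n+c}$, which thus maps to zero.
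\end{proof}

\subsection{The subgroup $H$}\label{sect:archH}

The group $H$ fixes $u_1$. We label $u_\pm$ so that the first factor $\mathfrak{sl}_2$ of $\mathfrak h$ has raising and lowering operators $X^+(u_+)$, $X^-(u_-)$, and the second has $X^+(u_-)$, $X^-(u_+)$. Regarding $X^+(u_-)$ as an element of $\wedge^2V$, put
\[ x_H=X^+(u_+)\wedge X^-(u_-)\wedge X^+(u_-),\qquad y_H=u_1^{\,r}\,X^+(u_-)^{\mu_2}\in V_\mu,\qquad\phi_H^\circ=\mathbf c_2(x_H\otimes y_H). \]
The vector $y_H$ is the highest weight vector of a summand $\mathbf1\boxtimes W$ of the multiplicity-free representation $V_\mu|_H$, where $\dim W=2\mu_2+1=\ell-1$. The vector $x_H$ picks out the component of a 3-form on $Y_H$ which has type $(1,1)$ on the first factor and $(1,0)$ on the second. So $\phi^\circ_H$ is the vector appearing in \eqref{eq:Hperiod}.

\begin{proposition}\label{prop:archH}
Every $\mathfrak h$-equivariant map $D_2\to\mathbf1\boxtimes D_\ell^-$ is zero. Every non-zero $\mathfrak h$-equivariant map $D_2\to\mathbf1\boxtimes D_\ell^+$ sends $\phi_H^\circ$ to a non-zero lowest weight vector.
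\end{proposition}

\begin{proof}
Let $\lambda$ be the composite of the given map with the projection to the extreme weight line of $D_\ell^\pm$. The target is irreducible, so the map is zero if $\lambda$ is. We argue along the filtration as before.

For $D_\ell^-$, the form $\lambda$ kills the images of $X^-(u_\pm)$, and it is supported in $\SO(2)$-weight $-(\mu_2+1)$. Every monomial of this weight in $\gr D_2$ involves an element of $\fp^-$. Since $R_{n+1}=u_+R_n+u_-R_n$, relation (R1) shows that it lies in the sum of the images of $X^-(u_\pm)$. So $\lambda=0$.

For $D_\ell^+$, the form $\lambda$ kills the images of $X^+(u_\pm)$. It is supported in $\SO(2)$-weight $\mu_2+1$, and in the $K_M$-weight of $u_-^{\mu_2+1}$. Modulo those images, the part of $\gr D_2$ with these weights is spanned by the elements
\[ X^+(u_1)^c\,[u_1^{\,n+c-\mu_2-1}u_-^{\mu_2+1}],\qquad c\ge0, \]
and (R2) becomes $X^+(u_1)[u_1y]=0$. Since $n-\mu_2-1=r+1\ge1$, the elements with $c\ge1$ vanish. So $\lambda$ is determined by its value on $u_1^{r+1}u_-^{\mu_2+1}\in\tau_2$. Finally, $x_H$ projects to a non-zero multiple of $u_1u_-$, and $y_H$ to $u_1^ru_-^{\mu_2}$. So $\phi_H^\circ$ is a non-zero multiple of this vector.
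\end{proof}

\section{Local integrals at $p$}

Let $\Xi_p$ be an irreducible tempered representation of $G(\QQ_p)$ defined over $\Qb$, with an inner product which is algebraic on algebraic vectors. We take Haar measures giving algebraic volumes to compact open subgroups. The local integral in \eqref{eq:FM} is
\[ \alpha_p=\int_{T(\QQ_p)}\int_{N(\QQ_p)}(xhv,v)\,\psi_{S_0}(x)^{-1}\,dx\,dh. \]
The inner integral means the common value over all large compact open subgroups, and the outer one converges \cite[\S1.3]{FM1}. The integral $Z_p$ is defined in Theorem \ref{thm:theta}(iii).

\begin{lemma}\label{lem:finite}
For algebraic data, $Z_p$ and $\alpha_p$ are algebraic.
\end{lemma}

\begin{proof}
We use the following observation. If a convergent series $\sum a_n$ has algebraic terms and a rational generating function, then that function has algebraic coefficients, and so the sum is algebraic.

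The integral $Z_p$ is the value of a doubling zeta integral at a point of absolute convergence. The zeta integral is a rational function of $p^{-s}$ (see \cite{Ya}). Its coefficients are integrals of locally constant $\Qb$-valued functions over compact open sets. So the observation applies.

If $T(\QQ_p)$ is compact, then $\alpha_p$ is a finite sum. Otherwise, let $h$ generate $T(\QQ_p)$ modulo its maximal compact subgroup. After averaging $v$ over that subgroup, we have
\[ \alpha_p=\sum_{n\in\ZZ}a_n,\qquad a_n=\int_{N(\QQ_p)}(xh^nv,v)\,\psi_{S_0}(x)^{-1}\,dx\in\Qb. \]
Write $N=N_-N_0N_+$, where $h$ contracts $N_-$, centralises $N_0$ and expands $N_+$. Let $K_0\subset M(\QQ_p)$ be a small principal congruence subgroup fixing $v$, and let $n\ge0$. Both $h^nv$ and $v$ are fixed by $K_0\cap h^nK_0h^{-n}$, so we may average the character $\psi_{S_0}$ over this group. The effect is to restrict the integral to
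\[ N_-^\circ\,N_0^\circ\,(h^nN_+^\circ h^{-n}), \]
where the $N_*^\circ$ are compact open subgroups independent of $n$. Hence $a_n=p^n(h^nv_1,v_2)$, for vectors $v_1,v_2$ independent of $n$. By Casselman's theorem on the asymptotics of matrix coefficients, this sequence eventually satisfies a linear recurrence. The same holds for $n\le0$, so the observation applies to both halves of the sum.
\end{proof}

\end{document}
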